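\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}[proposition]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\ve}{\varepsilon}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}\quad}

\begin{document}

\begin{center}
{\Large\bf Distance Potentials on Area Minimizing Hypersurfaces}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\tableofcontents}

\section{Introduction}

For a linear elliptic equation, the strict maximum principle has a quantitative companion, the Harnack inequality. Two ordered solutions which are close at one point are close everywhere, at a comparable rate. For nonlinear equations one usually obtains such a statement by linearizing along one of the two solutions.

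For minimal hypersurfaces this step breaks down at singular points. Near such a point, two disjoint hypersurfaces need not be graphs over each other, however close they are. The strict maximum principle is known to survive. In this paper we find its sharp quantitative form when one of the hypersurfaces minimizes area.

\head{The Separation Problem}
Let $M^n\subset\R^{n+1}$, $n\ge3$, be an area minimizing boundary with an arbitrary singular set. Let $N$ be disjoint from $M$, for instance the support of a stationary $n$-varifold, and put $d=\dist(\cdot,N)$. We ask how the smallness of $d$ at one point of $M$ restricts $d$ on the rest of $M$. Informally, the answers are as follows. All constants depend only on $n$.

\begin{itemize}
\item Up to a bounded factor, $d|_M$ is a \emph{Newtonian potential} $\int|x-y|^{2-n}d\mu(y)$. In particular, it is comparable to a superharmonic function on $M$.
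\item The function $d$ satisfies a \emph{Harnack inequality} with the optimal exponent $n/(n-2)$, including the weak endpoint estimate.
\item The \emph{volume} between two ordered area minimizers is bounded linearly by their distance at any one point.
\item For \emph{functions of least gradient}, the one-dimensional Sobolev embedding $W^{1,p}\subset C^{0,1-1/p}$ holds locally in all these dimensions.
\end{itemize}

\subsection{Background and Overview}

\head{Maximum Principles}
Simon [S] proved the strict maximum principle for singular area minimizing hypersurfaces; see also Moschen [Mo]. Solomon and White [SW] treated a smooth hypersurface touched by a stationary varifold. Ilmanen [I] and Wickramasekera [Wi] obtained versions for two singular stationary hypersurfaces. These results are qualitative.

\head{Known Estimates}
Bombieri and Giusti [BG] proved the Harnack inequality for \emph{linear} equations on area minimizing boundaries. Simon applies it to the Jacobi field which arises when two minimizers converge to each other. This limit argument was developed further by Wang [Wa] and by Chodosh, Mantoulidis and Schulze [CMS], who show that ordered minimizers separate superlinearly near singular points. It uses graphical convergence on compact parts of the regular set. Nonlinear measure estimates for nearly \emph{flat} configurations are due to Caffarelli and C\'ordoba [CC] and to Savin [Sa].

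Our estimates concern the distance itself, on all of $M$. We assume no flatness, no condition on tangent cones, and no regularity or area bound for $N$. We know of no earlier sharp estimate in this setting. The problem is the natural quantitative counterpart of the theorems above; we do not claim that it has been stated as a formal conjecture.

\head{Method}
A two-point argument shows that
\[
 d\,\Delta d\le \tfrac{n-1}{n}\,|\nabla d|^4
\]
on the regular part of $M$. Since $|\nabla d|\le1$, the function $d^{1/n}$ is superharmonic. This loses a factor $n$ in all exponents, and the main task is to remove that loss.

We first fit a sum $U$ of Green's functions to $d$, so that $U$ dominates $d$ and is comparable to $d$ around its poles. We then correct $U$ by a bounded factor to obtain a subsolution of the inequality above. The difficulty is that $\nabla U$ may be large where $M$ is strongly curved. We estimate it in terms of the regularity scale of $M$. The H\"older continuity from [BG] then gains just enough to make the Green potential of the error comparable to $U$ or smaller.

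\subsection{Statement of the Results}

\head{Conventions}
Throughout, $n\ge3$. Balls $B_\rho(x)$ are open balls of $\R^{n+1}$, and $B_\rho=B_\rho(0)$. An \emph{area minimizer} in an open set $\Omega$ is the support $M=\partial E\cap\Omega$ of the perimeter measure of a set $E$ which locally minimizes perimeter in $\Omega$. We represent $E$ by the open set of its points of density one. The operators $\nabla$ and $\Delta$ act on the regular part $\reg M$, and integrals over $M$ refer to $\Ha^n$.

The letters $c,C$ denote positive constants depending only on $n$, and $f\asymp g$ means $cg\le f\le Cg$. The number $L=L(n)$ is a large constant, which will be enlarged finitely many times. For a Radon measure $\mu$ we set
\[
 I\mu(x):=\int|x-y|^{2-n}\,d\mu(y).
\]
This function is superharmonic on every minimal hypersurface, by (\ref{newton}) below.

\begin{definition}[Barriers]
A nonempty, relatively closed set $N\subset\Omega$ is a \textbf{barrier} in $\Omega$ if the following holds. Whenever $\phi$ is $C^2$ near $y\in N$, $D\phi(y)\neq0$, and $\phi|_N$ has a local maximum at $y$, the trace of $D^2\phi(y)$ on the hyperplane $D\phi(y)^\perp$ is $\le0$.
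\end{definition}

The support of any nonzero stationary $n$-varifold is a barrier, by [SW] or [Wh]. So is the closed epigraph of a $C^2$ supersolution of the minimal surface equation.

We state the local results at unit scale. They apply to other balls after translation and dilation.

\begin{theorem}[Potential Representation]\label{T1}
Let $M$ be an area minimizer and $N$ a barrier in $\Omega$, with $0\in M$ and $M\cap N=\emptyset$. Put $d=\dist(\cdot,N)$.
\begin{enumerate}
\item[(i)] If $\Omega=B_L$, there is a finite measure $\mu$ on $M\cap B_2$ with
\[ d\asymp I\mu\quad\text{on } M\cap B_1. \]
\item[(ii)] If $\Omega=\R^{n+1}$, there is a Radon measure $\mu$ on $M$ with
\[ d\asymp \dist(M,N)+I\mu\quad\text{on } M. \]
\end{enumerate}
\end{theorem}

\begin{theorem}[Harnack Inequality for the Distance]\label{T2}
In the situation of Theorem \ref{T1}(i), let $\delta=\inf_{M\cap B_1}d$.
\begin{enumerate}
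\item[(i)] For every $t>0$,
\[ \Ha^n\big(\{x\in M\cap B_1: d(x)>t\}\big)\le C\,(\delta/t)^{n/(n-2)}. \]
In particular, $\|d\|_{L^p(M\cap B_1)}\le C(n,p)\,\delta$ for $1\le p<n/(n-2)$.
\item[(ii)] For all $x,y\in M\cap B_1$,
\[ d(x)\ge c\,\frac{d(y)^{n-1}}{(d(y)+|x-y|)^{n-2}}. \]
\end{enumerate}
\end{theorem}

\begin{remark}
The exponents in Theorem \ref{T2} are optimal for every $n\ge3$, already for smooth minimal $N$. Also, the theorem fails if $M$ is merely minimal; see Example \ref{cat}. For a hyperplane $M$, Theorem \ref{T1}(ii) has a converse, Proposition \ref{converse}. In that case it characterizes the distance functions of barriers, up to bounded factors, among positive Lipschitz functions.
\end{remark}

\head{Pairs and Families of Minimizers}
When both hypersurfaces minimize area, we can also control the region between them.

\begin{theorem}[Quantitative Strict Maximum Principle]\label{T3}
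Let $E\subset F$ minimize perimeter in $B_L$. Suppose that $0\in\partial E$ and $\delta:=\dist(0,\partial F)\le1$.
\begin{enumerate}
\item[(i)] Every point of $\partial E\cap B_1$ lies within distance $C\delta^{1/(n-1)}$ of $\partial F$. The same holds with $E$ and $F$ interchanged.
\item[(ii)] $|(F\setminus E)\cap B_1|\le C\,\delta$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Functions of Least Gradient]\label{T4}
Let $u$ have least gradient in $B_L$. For any two Lebesgue points $x,y\in B_1$ of $u$,
\[ \big|\{z\in B_2: u(y)<u(z)<u(x)\}\big|\le C\,|x-y|. \]
If in addition $u\in W^{1,p}(B_2)$ for some $p\in(1,\infty)$, then
\[ |u(x)-u(y)|\le C\,\|Du\|_{L^p(B_2)}\,|x-y|^{1-1/p}. \]
\end{theorem}

\begin{remark}
Parallel hyperplanes show that Theorem \ref{T3}(ii) is sharp. Monotone functions of one variable do the same for Theorem \ref{T4}. A linear bound in Theorem \ref{T3}(i) is impossible for $n\ge7$: the leaves of the foliation of [BDG] at distance $\ve$ from the vertex of the Simons cone in $\R^8$ have distance $\asymp\ve^3$ from its link. We do not determine the best exponent in Theorem \ref{T3}(i), where $N$ is also required to minimize area.
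\end{remark}

\head{Plan of the Paper}
Chapter 2 contains the differential inequality for $d$ and a way to produce subsolutions. Chapter 3 gives estimates for the Green's function of $M$. We prove Theorem \ref{T1} in Chapter 4. The other theorems and the sharpness statements follow in Chapter 5. The results quoted from the literature are listed in the appendix as (F1)--(F5).

\section{Distance Functions and Comparison}

In this chapter $M$ is an area minimizer, $N$ is a barrier disjoint from $M$, and $\theta:=(n-1)/n$. We only consider points $x\in\reg M$ whose distance to $N$ is attained at a point of $N$.

\subsection{A Differential Inequality}

Differential inequalities for the distance between minimal hypersurfaces go back to Ilmanen [I]. We use the familiar device of moving both endpoints of a shortest segment, cf.\ [A]. For us it matters that the error is of fourth order in the gradient and that $\theta<1$.

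\begin{lemma}\label{twopoint}
Let $\psi$ be a $C^2$ function near $x$ on $\reg M$, with $\psi\le d$ and $\psi(x)=d(x)$. Then, at $x$,
\[ |\nabla\psi|\le1\qquad\text{and}\qquad \psi\,\Delta\psi\le\theta\,|\nabla\psi|^4. \]
\end{lemma}

\begin{proof}
Let $y\in N$ be nearest to $x$ and put $e=(x-y)/d(x)$. The function $|\cdot-y|-\psi$ on $M$ has a local minimum at $x$. Hence $\nabla\psi(x)$ is the tangential part of $e$, and $s:=|\nabla\psi(x)|^2\le1$.

Put $\gamma=\sqrt{1-s}$ and let $\pi$ be the orthogonal projection onto $e^\perp$. The cosine of the angle between the hyperplanes $e^\perp$ and $T_xM$ is $\gamma$. So there are orthonormal bases $(v_i)$ of $e^\perp$ and $(w_i)$ of $T_xM$ with
\[ w_i=v_i\ \text{ for } i<n,\qquad \pi w_n=\gamma v_n. \]
For $\tau>0$ and $z$ near $y$, define
\[
 X(z)=\exp^M_x\Big(\tau^{-1}\sum_i\langle z-y,v_i\rangle w_i\Big),\qquad
 \phi(z)=\psi(X(z))-|X(z)-z|.
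\]
Then $\phi\le0$ on $N$, $\phi(y)=0$ and $D\phi(y)=e$. If $\vec A$ is the vector-valued second fundamental form of $M$, then
\[
 D^2\phi(y)(v_i,v_i)=\tau^{-2}\Big(\nabla^2\psi(w_i,w_i)-\langle e,\vec A(w_i,w_i)\rangle-\frac{|\pi w_i-\tau v_i|^2}{d(x)}\Big).
\]
We sum over $i$. Since $M$ is minimal and $N$ is a barrier,
\[ d(x)\,\Delta\psi(x)\le(n-1)(1-\tau)^2+(\gamma-\tau)^2. \]
For $\tau=(n-1+\gamma)/n$ the right side equals $\theta(1-\gamma)^2$. Finally, $0\le1-\gamma\le1-\gamma^2=s$.
\end{proof}

\subsection{Subsolutions}

We call a positive $C^2$ function $w$ on an open subset of $\reg M$ a \textbf{strict subsolution} if
\begin{equation}\label{sub}
 w\,\Delta w>\theta\,\min\{1,|\nabla w|^2\}\,|\nabla w|^2.
\end{equation}

\begin{lemma}[Comparison]\label{comp}
If $w$ is a strict subsolution, then $w^{1/n}-d^{1/n}$ has no positive local maximum.
\end{lemma}

\begin{proof}
For a positive function $h$, $f=h^n$ and any number $s$, we have
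\begin{equation}\label{power}
 f\Delta f-\theta s|\nabla f|^2=n\,h^{2n-2}\big(h\Delta h+(n-1)(1-s)|\nabla h|^2\big).
\end{equation}
Put $v=w^{1/n}$ and suppose that $v-d^{1/n}$ has a local maximum $m>0$ at $x$. Then $v-m>0$ near $x$, and $\psi=(v-m)^n$ touches $d$ from below at $x$. Also $|\nabla\psi|\le|\nabla w|$. By Lemma \ref{twopoint} and (\ref{power}), we have at $x$
\[
 s:=|\nabla\psi|^2\le s_0:=\min\{1,|\nabla w|^2\},\qquad (v-m)\Delta v\le-(n-1)(1-s)|\nabla v|^2.
\]
In particular $\Delta v\le0$, so
\[ v\Delta v\le(v-m)\Delta v\le-(n-1)(1-s_0)|\nabla v|^2. \]
By (\ref{power}) this contradicts (\ref{sub}).
\end{proof}

The next lemma turns the construction of subsolutions into a linear problem. Expressions of the form $Ue^{-Y/U}$ are known from lower bounds for Schr\"odinger and semilinear equations, cf.\ [GV].

\begin{lemma}[Exponential Correction]\label{expo}
Let $a,\kappa\in(0,1]$. Let $U>0$ be harmonic, and let $Y\ge0$ be a $C^2$ function with
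\[ -\Delta Y>(2n)^3\,\frac{|\nabla U|^{2+a}}{U}. \]
Then $w=\kappa\,U e^{-Y/U}$ is a strict subsolution.
\end{lemma}

\begin{proof}
Put $b=\nabla\log U$ and $p=\nabla\log w=b-\nabla(Y/U)$. Since $\Delta U=0$,
\[ \frac{\Delta w}{w}=|p-b|^2-\frac{\Delta Y}{U}>|p-b|^2+(2n)^3U^a|b|^{2+a}. \]
We must show that the right side is at least $\theta\min\{1,w^2|p|^2\}|p|^2$.

If $|p|\ge2n|b|$, then $|p-b|^2\ge(1-\frac1{2n})^2|p|^2\ge\theta|p|^2$. If $|p|<2n|b|$, we use $w\le U$ to get
\[ \min\{1,w^2|p|^2\}\,|p|^2\le w^a|p|^{2+a}\le(2n)^3U^a|b|^{2+a}.\qedhere \]
\end{proof}

\section{Green's Functions and the Regularity Scale}

We fix $\Lambda\ge4$ and assume $L\ge100\Lambda/\beta$, with $\beta$ from (F2). Let $M\ni0$ be an area minimizer in $B_L$. The number $\Lambda$ will be chosen at the end of Step 3 in Ch.~\ref{main}. \textbf{Up to that point, all constants are independent of $\Lambda$ and $L$.}

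\subsection{Two-Sided Bounds}

Let $\nu$ be the unit normal of $\reg M$. By minimality, $\Delta|x|^2=2n$ and, for $x\ne y$,
\begin{equation}\label{newton}
 \Delta_x|x-y|^{2-n}=-n(n-2)\,|x-y|^{-n-2}\langle x-y,\nu\rangle^2\le0.
\end{equation}

We keep extremal points away from the singular set by means of an Evans function. The compact set $S=\sing M\cap\overline{B_{L/2}}$ has $\Ha^{n-2}(S)=0$. For each $k\ge1$, cover it by finitely many balls $B_{r_{kl}}(x_{kl})$ with $x_{kl}\in S$ and $\sum_l r_{kl}^{n-2}\le2^{-k}$. Put
\[ Z(x)=L^2-|x|^2+\sum_{k,l}r_{kl}^{n-2}|x-x_{kl}|^{2-n}. \]
Then $Z$ is smooth and positive on $\reg M$, and
\begin{equation}\label{evans}
 \Delta Z\le-2n,\qquad Z(x)\to\infty\ \text{ as } x\to S.
\end{equation}

Let $G$ be the minimal Green's function of the manifold $\reg M$, so that $-\Delta G(\cdot,y)=\delta_y$. We set $G=0$ between different components.

\begin{lemma}\label{green}
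We have $G(x,y)\le C|x-y|^{2-n}$ for all $x,y\in\reg M$. If $x,y\in\reg M\cap B_\Lambda$, then also $G(x,y)\ge c|x-y|^{2-n}$.
\end{lemma}

\begin{proof}
By (\ref{newton}), a dimensional multiple $g$ of $|\cdot-y|^{2-n}$ satisfies $-\Delta g\ge\delta_y$. It therefore dominates the Dirichlet Green's functions of all compact subdomains. This gives the existence of $G$ and the upper bound.

For the lower bound put $\rho=|x-y|$. Choose $\phi\in C_c^\infty(B_\rho(y))$ with $\phi(y)=1$ and $|D^2\phi|\le C\rho^{-2}$. By minimality $|\Delta\phi|\le C\rho^{-2}$. For $\ve>0$ the function
\[ \int G(\cdot,z)\,|\Delta\phi|(z)\,dz-\phi+\ve Z \]
is strictly superharmonic on $\reg M$ and nonnegative outside a compact subset. Hence it is nonnegative. Evaluating at $y$ and letting $\ve\to0$, we get
\[ \int_{M\cap B_\rho(y)}G(y,z)\,dz\ge c\rho^2. \]
Now apply (F2) in $B_{2\rho/\beta}(y)$ to $\min\{G(y,\cdot),k\}$ and let $k\to\infty$.
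\end{proof}

Since $|z-y|\le2\max\{|z-x|,|x-y|\}$, the lemma gives the usual 3G inequality, cf.\ [CFZ]. For $x,y,z\in\reg M\cap B_\Lambda$,
\begin{equation}\label{3G}
 G(z,x)\,G(x,y)\le C\,G(z,y)\,\big(|x-z|^{2-n}+|x-y|^{2-n}\big).
\end{equation}

\subsection{Gradient Bounds}

For $x\in\reg M$, the \textbf{regularity scale} $r(x)$ is the supremum of all $s$ such that $B_s(x)\subset B_L$, $M\cap B_s(x)$ is regular, and $|A|\le1/s$ there. Let $\alpha\in(0,1)$ be the H\"older exponent in (F2). From now on
\[ a:=\alpha/2. \]

\begin{proposition}\label{kato}
Let $y,z\in\reg M\cap B_\Lambda$ and $\rho>0$. Put
\[ T_\rho=\{x\in\reg M\cap B_\Lambda:\ \rho\le|x-y|<2\rho\}. \]
Then
\[ \int_{T_\rho}|x-z|^{2-n}\,|\nabla_x\log G(x,y)|^{2+a}\,dx\le C\rho^{-a}. \]
\end{proposition}

\begin{proof}
We may assume $\rho\le2\Lambda$, since otherwise $T_\rho$ is empty. Put $s(x)=\min\{r(x),\rho\}$.

Let $x\in T_\rho$. On $\reg M\cap B_{\rho/2}(x)$ the function $G(\cdot,y)$ is harmonic and bounded by $C\rho^{2-n}$. By (\ref{holder}), its oscillation on $B_{s(x)/2}(x)$ is at most $C(s(x)/\rho)^\alpha\rho^{2-n}$. On this smaller ball $M$ is smooth with $|A|\le1/s(x)$. The interior gradient estimate and the lower bound in Lemma \ref{green} therefore give
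\[ |\nabla_x\log G(x,y)|\le C\rho^{-1}\big(\rho/s(x)\big)^{1-2a}. \]
Since $(2+a)(1-2a)\le2-2a$ and $s\le\rho$, it follows that
\begin{equation}\label{grad}
 |\nabla_x\log G(x,y)|^{2+a}\le C\rho^{-3a}\,s(x)^{2a-2}\qquad\text{on } T_\rho.
\end{equation}

Let $z'\in M\cap B_\Lambda$ and $\sigma\le8\rho$. By (F1) and (F3), $\int_{M\cap B_\sigma(z')}s^{-2}\le C\sigma^{n-2}$. H\"older's inequality yields
\begin{equation}\label{morrey}
 \int_{M\cap B_\sigma(z')}s^{2a-2}\le C\sigma^{n-2+2a}.
\end{equation}
If $|z-y|\ge4\rho$, then $|x-z|\ge2\rho$ on $T_\rho$, and we use (\ref{morrey}) on $B_{2\rho}(y)$. Otherwise $T_\rho\subset B_{8\rho}(z)$, and we sum (\ref{morrey}) over dyadic annuli around $z$. In both cases
\[ \int_{T_\rho}|x-z|^{2-n}s(x)^{2a-2}\,dx\le C\rho^{2a}. \]
Together with (\ref{grad}) this is the assertion.
\end{proof}

\section{The Potential Representation}

We now work in the situation of Theorem \ref{T1}(i). If $d(0)\ge2$, then $d\asymp d(0)$ on $B_1$. In that case $\mu=d(0)\,\Ha^n|_{M\cap B_1}$ has the required property, by (F1).

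So we assume $d(0)<2$. Then $d<3$ on $B_1$. For $x\in B_\Lambda$, every nearest point of $\overline N$ lies in $B_{2\Lambda+2}$ and hence belongs to $N$. Thus Chapter 2 applies on $\reg M\cap B_\Lambda$.

\subsection{Fitting a Potential to the Distance}

We use the symmetric kernel
\[ k(x,y)=\big(|x-y|+d(x)+d(y)\big)^{2-n},\qquad x,y\in M. \]
Since $d$ is $1$-Lipschitz, $k(x,y)\asymp(|x-y|+d(y))^{2-n}$ and
\begin{equation}\label{kh}
 k(x,z)\ge\Big(\frac{d(y)}{d(y)+2|x-y|}\Big)^{n-2}k(y,z)\qquad\text{for all } x,y,z\in M.
\end{equation}

\begin{lemma}\label{fit}
There are finitely many points $y_j\in\reg M\cap B_1$ and numbers $m_j>0$ with the following properties. Write
\[ d_j=d(y_j),\qquad K_j=M\cap\overline{B_{d_j/10}(y_j)},\qquad P=\sum_j m_j\,k(\cdot,y_j). \]
Then
\begin{enumerate}
\item[(i)] $P\ge c\,d$ on $M\cap B_1$;
\item[(ii)] $P\le C\,d$ on each $K_j$;
\item[(iii)] $P(x)^{n-1}\le C\,d_j\,(|x-y_j|+d_j)^{n-2}$ for all $x\in M$ and all $j$.
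\end{enumerate}
\end{lemma}

\begin{proof}
The closure of $M\cap B_1$ is compact, $d$ is positive on it, and regular points are dense. So it is covered by finitely many balls $B_{d_j/10}(y_j)$ with $y_j\in\reg M\cap B_1$.

As in Gauss' variational problem, we minimize
\[ \tfrac12\sum_{i,j}k(y_i,y_j)\,m_im_j-\sum_j d_jm_j\qquad\text{over all } m_j\ge0. \]
A minimizer exists, because all $k(y_i,y_j)$ are positive. It satisfies $P(y_j)\ge d_j$ for all $j$, with equality when $m_j>0$. On $K_j$ we have $d\asymp d_j$, and $P\asymp P(y_j)$ by (\ref{kh}). This proves (i). We now discard the indices with $m_j=0$. Then $P(y_j)=d_j$ for all $j$, and (ii) follows.

For (iii), fix $x$, put $\varrho_l=|x-y_l|+d_l$, and choose $i$ with $\varrho_i$ minimal. For every $l$,
\[ |y_i-y_l|+d_i+d_l\le\varrho_i+\varrho_l\le2\varrho_l. \]
Hence $k(x,y_l)\le\varrho_l^{2-n}\le2^{n-2}k(y_i,y_l)$, and so $P(x)\le2^{n-2}P(y_i)=2^{n-2}d_i$. On the other hand $d_i+2|y_i-y_j|\le4\varrho_j$, and (\ref{kh}) gives
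\[ d_j=P(y_j)\ge\Big(\frac{d_i}{4\varrho_j}\Big)^{n-2}P(y_i)=\frac{d_i^{\,n-1}}{(4\varrho_j)^{n-2}}. \]
These two inequalities imply (iii).
\end{proof}

The lemma used only that $d$ is positive and $1$-Lipschitz. We now use the barrier property to extend (ii) to all of $M\cap B_1$.

\subsection{The Lower Bound for the Distance}\label{main}

\begin{proposition}\label{lower}
We have $P\le C\,d$ on $M\cap B_1$. Hence $P\asymp d$ there.
\end{proposition}

\begin{proof}
Put $G_j=G(\cdot,y_j)$ and
\[ \mathcal D=(\reg M\cap B_\Lambda)\setminus\bigcup_jK_j,\qquad U=\sum_j m_jG_j,\qquad m=\sum_j m_j. \]
The function $U$ is harmonic on $\mathcal D$. There $|x-y_j|>d_j/10$ for all $j$, so Lemma \ref{green} gives
\begin{equation}\label{UP}
 U\asymp P\qquad\text{on }\mathcal D.
\end{equation}

\head{Step 1 (The Potential of the Error)}
We claim that
\begin{equation}\label{W}
 W(z):=(2n)^3\int_{\mathcal D}G(z,x)\,\frac{|\nabla U|^{2+a}}{U}(x)\,dx\le C\,U(z)\qquad\text{for } z\in\mathcal D.
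\end{equation}
The vector $\nabla\log U$ is the convex combination of the $\nabla\log G_j$ with weights $m_jG_j/U$. By Jensen's inequality,
\[
 \frac{|\nabla U|^{2+a}}{U}=U^{1+a}|\nabla\log U|^{2+a}\le\sum_j m_jG_jV_j,\qquad V_j:=U^a\,|\nabla\log G_j|^{2+a}.
\]
In view of (\ref{3G}), it suffices to show that
\begin{equation}\label{V}
 \int_{\mathcal D}|x-z|^{2-n}\,V_j(x)\,dx\le C\qquad\text{for all $j$ and all } z\in\reg M\cap B_\Lambda.
\end{equation}
Note that this includes $z=y_j$.

Fix $j$. The set $\mathcal D$ is covered by the annuli $T_\rho$ around $y_j$ with $\rho=2^l d_j/10$, $l\ge0$. On $\mathcal D\cap T_\rho$, (\ref{UP}) and Lemma \ref{fit}(iii) give
\[ U\le C\rho\,(d_j/\rho)^{1/(n-1)}\le C\rho\,2^{-l/(n-1)}. \]
By Proposition \ref{kato}, this annulus contributes at most $C2^{-la/(n-1)}$ to the integral in (\ref{V}). Summing over $l$ proves (\ref{V}), and hence (\ref{W}).

\head{Step 2 (A Subsolution)}
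The function $|\nabla U|^{2+a}/U$ is $C^1$ on $\mathcal D$. So $W$ is $C^2$ there, with $-\Delta W=(2n)^3|\nabla U|^{2+a}/U$.

By Lemma \ref{fit}(ii) and (\ref{UP}), we can choose dimensional constants $c_1,\kappa\in(0,1]$ with $c_1P\le d$ on each $K_j$ and $\kappa U\le c_1P$ on $\mathcal D$. For $\ve>0$ put
\[ w_\ve=\kappa\,U\exp\Big(-\frac{W+\ve Z}{U}\Big)\le c_1P. \]
By (\ref{evans}) and Lemma \ref{expo}, $w_\ve$ is a strict subsolution on $\mathcal D$.

\head{Step 3 (Comparison)}
The closure of $\mathcal D$ in $\R^{n+1}$ is compact. We examine $w_\ve^{1/n}-d^{1/n}$ along a sequence in $\mathcal D$ which converges to a point $x_\infty\notin\mathcal D$.
\begin{itemize}
\item If $x_\infty\in K_j$, the upper limit is $\le0$, because $P$ and $d$ are continuous and $c_1P\le d$ on $K_j$.
\item If $x_\infty\in\sing M$, then $w_\ve\to0$, because $U$ is bounded on $\mathcal D$ and $Z\to\infty$.
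\item If $|x_\infty|=\Lambda$, the upper limit is at most $\big(m(\Lambda-1)^{2-n}\big)^{1/n}$.
\end{itemize}
By Lemma \ref{comp}, therefore,
\[ w_\ve^{1/n}\le d^{1/n}+\big(m(\Lambda-1)^{2-n}\big)^{1/n}\qquad\text{on }\mathcal D. \]
Let $\ve\to0$. By (\ref{UP}) and (\ref{W}), the limit of $w_\ve$ is at least $c_2P$, where $c_2=c_2(n)$ does not depend on $\Lambda$. On $M\cap B_1$ we have $P\ge8^{2-n}m$, since $d<3$ there.

We now fix $\Lambda=\Lambda(n)$ so that $(\Lambda-1)^{2-n}\le2^{-n}8^{2-n}c_2$. Then
\[ (c_2P)^{1/n}\le d^{1/n}+\tfrac12(c_2P)^{1/n}\qquad\text{on }\mathcal D\cap B_1. \]
Together with Lemma \ref{fit}(ii), this gives $P\le Cd$ on $\reg M\cap B_1$. The singular points follow by continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $\mu_y$ be the restriction of $\Ha^n$ to $M\cap B_{d(y)/10}(y)$, normalized to mass one. Then
\begin{equation}\label{smear}
 I\mu_y(x)\asymp k(x,y)
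\end{equation}
for $x,y\in M\cap B_1$, and for all $x,y\in M$ in case (ii). Indeed, for $|x-y|\ge d(y)/5$ both sides are $\asymp|x-y|^{2-n}$. Otherwise both are $\asymp d(y)^{2-n}$, by (F1). So (i) follows from Proposition \ref{lower}, with $\mu=\sum_j m_j\mu_{y_j}$.

For (ii) we apply Proposition \ref{lower} at every scale $R>d(0)$. This gives finite measures $\lambda_R$ on $M$ with
\[ d\asymp\int k(\cdot,y)\,d\lambda_R(y)\qquad\text{on } M\cap B_R. \]
The measures $k(0,\cdot)\lambda_R$ have mass $\asymp d(0)$. Along a sequence $R\to\infty$ they converge weakly on the one-point compactification of $M$. For fixed $x$, the function $y\mapsto k(x,y)/k(0,y)$ is continuous and tends to $1$ at infinity. Hence there are a number $b\ge0$ and a Radon measure $\lambda$ on $M$ with
\[ d\asymp b+\int k(\cdot,y)\,d\lambda(y)\qquad\text{on } M. \]
By (\ref{smear}), $d\asymp b+I\mu$ for $\mu=\int\mu_y\,d\lambda(y)$. This measure is locally finite, because $I\mu(0)<\infty$. Finally $cb\le\dist(M,N)\le d$, so we may replace $b$ by $\dist(M,N)$.
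\end{proof}

\section{Applications and Sharpness}

\subsection{Harnack Inequalities}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\mu$ be the measure from Theorem \ref{T1}(i) and $\|\mu\|$ its mass. On $B_1$ we have $I\mu\ge3^{2-n}\|\mu\|$, so $\|\mu\|\le C\delta$.

Put $Q=\{x\in M\cap B_1:d(x)>t\}$. By (F1), $\int_Q|x-y|^{2-n}dx\le C\,\Ha^n(Q)^{2/n}$ for all $y\in M\cap B_2$. Hence
\[ t\,\Ha^n(Q)\le C\int_Q I\mu\le C\,\delta\,\Ha^n(Q)^{2/n}, \]
which is (i). Assertion (ii) is trivial when $d(0)\ge2$. Otherwise it follows from $d\asymp P$ and (\ref{kh}).
\end{proof}

\subsection{Ordered Minimizers}

\begin{proof}[Proof of Theorem \ref{T3}]
Suppose first that the two boundaries meet in $B_{\beta L}$. By (F4) their regular parts meet there. A regular point of $\partial E$ which lies on $\partial F$ is regular for $\partial F$, since the tangent cones of $\partial F$ at this point lie in a halfspace. Near such a point the boundaries coincide, by the classical maximum principle. Hence $\partial F\cap\reg\partial E$ is open and closed in $\reg\partial E$.

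By the connectedness statement in (F2), $\partial E\cap B_{\beta L}\subset\partial F$. In particular $0\in\partial F$, and the reverse inclusion follows in the same way. Two nested minimizing sets with the same nonempty boundary in a ball coincide in that ball: their difference has zero perimeter there and is not the whole ball. So there is nothing to prove in this case.

After enlarging $L$, we may thus assume that the boundaries are disjoint. We may also assume that Theorem \ref{T2} applies to both of them on all balls used below. Put $d=\dist(\cdot,\partial F)$.

\head{Step 1 (Hausdorff Distance)}
For $y\in\partial E\cap B_1$ we have $d(y)\le2$, so Theorem \ref{T2}(ii) gives $\delta=d(0)\ge c\,d(y)^{n-1}$. Next we interchange $E$ and $F$ and use the ball of radius $2$ around a point of $\partial F$ nearest to $0$. This proves (i).

\head{Step 2 (Thickness of $F\setminus E$)}
Let $x\in(F\setminus\overline E)\cap B_1$, and let $x'\in\partial E\cap B_2$ be a point of $\partial E$ nearest to $x$. We claim that
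\begin{equation}\label{thick}
 |x-x'|\le C\,d(x').
\end{equation}
Otherwise there is a sequence of counterexamples. We translate and dilate them so that $x_l'=0$, $|x_l|=1$ and $\dist(0,\partial F_l)\to0$. Since $|x-x'|\le1$, the new sets minimize perimeter in $B_{L-2}$. By (F1) we may assume that $E_l\to E_\infty$, $F_l\to F_\infty$ and $x_l\to x_\infty$.

By (i), applied at scale $3$, the limits have the same boundary in $B_3$, and this boundary contains $0$. As above, $E_\infty=F_\infty$ in $B_3$. However, $B_1(x_l)$ is disjoint from $\overline{E_l}$. By (i), the ball $B_{1/2}(x_l)$ misses $\partial F_l$ for large $l$, so it lies in $F_l\setminus E_l$. In the limit this is a contradiction.

\head{Step 3 (Volume)}
Choose a maximal disjoint family of balls $B_{d(x_i)/2}(x_i)$ with $x_i\in\partial E\cap B_2$. These balls lie in $B_4$. For any $x'\in\partial E\cap B_2$, the ball $B_{d(x')/2}(x')$ meets one of them. Then $d(x')\le3d(x_i)$ and $|x'-x_i|\le2d(x_i)$.

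By (\ref{thick}), the balls $B_{Cd(x_i)}(x_i)$ therefore cover $(F\setminus\overline E)\cap B_1$. Using (F1), and Theorem \ref{T2}(i) at scale $4$, we get
\[ |(F\setminus E)\cap B_1|\le C\sum_i d(x_i)^{n+1}\le C\int_{\partial E\cap B_4}d\le C\delta.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Let $u(y)<s<s'<u(x)$. By (F5), the sets $E=\{u>s'\}\subset F=\{u>s\}$ minimize perimeter. Both have density one at $x$ and density zero at $y$. So the segment from $x$ to $y$ meets both boundaries.

We apply Theorem \ref{T3}(ii) at scale $3$ around a point of $\partial E$ on this segment, again with $L$ enlarged. This gives $|\{s<u\le s'\}\cap B_2|\le C|x-y|$. The first assertion follows as $s\downarrow u(y)$ and $s'\uparrow u(x)$.

For each $s\in(u(y),u(x))$, the boundary of $\{u>s\}$ meets $B_1$. By (F1) its area in $B_2$ is at least $c$. If $u\in W^{1,p}(B_2)$, the coarea formula and H\"older's inequality give
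\[ c\,(u(x)-u(y))\le\int_{B_2\cap\{u(y)<u<u(x)\}}|Du|\le\|Du\|_{L^p(B_2)}\,(C|x-y|)^{1-1/p}.\qedhere \]
\end{proof}

\subsection{Examples and a Converse}

\begin{example}[Catenoids]\label{cat}
Let $M=\R^n\times\{0\}$. Let $N_\ve$ be the catenoid whose lower half is the graph of
\[ x\mapsto\int_{|x|}^\infty\big((s/\ve)^{2n-2}-1\big)^{-1/2}ds,\qquad|x|\ge\ve. \]
It is disjoint from $M$. For $\ve=1$, the function $d|_M$ is positive, continuous and asymptotic to $|x|^{2-n}/(n-2)$. By scaling,
\[ d(x)\asymp\ve^{n-1}(|x|+\ve)^{2-n}. \]
For small $\ve$ we thus have $\delta\asymp\ve^{n-1}$. Up to constants, Theorem \ref{T2}(i) is an equality for $C\delta\le t\le c\ve$, and Theorem \ref{T2}(ii) is an equality for $y=0$. The $L^p$ estimate fails for $p=n/(n-2)$.

Now interchange the two hypersurfaces. The distance to the hyperplane is $\asymp\ve$ on the upper half of $N_\ve\cap B_1$, while its infimum over $N_\ve\cap B_1$ is $\asymp\ve^{n-1}$. So Theorem \ref{T2}(i) fails for connected embedded minimal hypersurfaces of bounded area.
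\end{example}

\begin{proposition}[Converse on a Hyperplane]\label{converse}
Let $M=\R^n\times\{0\}$, and let $f>0$ be a $1$-Lipschitz function on $M$. Suppose that
\[ K^{-1}f\le b+I\mu\le Kf \]
for a number $b\ge0$ and a Radon measure $\mu$ on $M$. Then there is a barrier $N$ in $\R^{n+1}$, disjoint from $M$, such that $\dist(\cdot,N)$ is comparable to $f$ on $M$, with constants depending only on $n$ and $K$.
\end{proposition}

\begin{proof}
In this proof the constants may depend on $K$. Put
\[ \rho=\rho(x,y)=\big(|x-y|^2+f(y)^2\big)^{1/2}\asymp|x-y|+f(x)+f(y). \]
Averaging the hypothesis over $M\cap B_{f(x)/2}(x)$ gives $f(x)\asymp b+\int\rho^{2-n}d\mu(y)$. So (\ref{kh}), with $f$ in place of $d$, shows that
\begin{equation}\label{fh}
 \big(f(x)/\rho\big)^{n-1}\le C\,f(y)/\rho.
\end{equation}

Let $\eta=2/(n-1)$ and $g=\rho^{2-n}\big(1-c_0(f(y)/\rho)^\eta\big)$. We have
\[ \Delta_x\rho^{-q}=q(q+2-n)\rho^{-q-2}-q(q+2)f(y)^2\rho^{-q-4}. \]
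For small $c_0=c_0(n)>0$, it follows that $g\asymp\rho^{2-n}$ and $-\Delta_xg\ge c\,(f(y)/\rho)^\eta\rho^{-n}$.

The smooth function $Q=b+\int g(\cdot,y)\,d\mu(y)$ satisfies $Q\asymp f$ and
\[ |\nabla Q|\le C\int\rho^{1-n}d\mu\le C,\qquad|\nabla^2Q|\le C\int\rho^{-n}d\mu. \]
The measure $\rho^{2-n}\mu$ has mass at most $Cf(x)$. H\"older's inequality for this measure and (\ref{fh}) give
\[ |\nabla Q|^2|\nabla^2Q|\le Cf(x)^2\int\rho^{-n-2}d\mu\le C\int\big(f(y)/\rho\big)^\eta\rho^{-n}d\mu\le-C\Delta Q. \]
Hence, for small $\ve=\ve(n,K)$, the function $v=\ve Q$ is $1$-Lipschitz and satisfies
\[ (1+|\nabla v|^2)\Delta v-\nabla^2v(\nabla v,\nabla v)\le0. \]
Its closed epigraph $N$ is a barrier, and $\dist(\cdot,N)\asymp v\asymp f$ on $M$.
\end{proof}

\section{Appendix: Facts on Area Minimizing Boundaries}

We list the results on area minimizers used above. Here $M$ is an area minimizer and $z\in M$.

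\head{(F1) Area Bounds, Regularity and Compactness}
If $M$ minimizes area in $B_{2\sigma}(z)$, then $\Ha^n(M\cap B_\sigma(z))\asymp\sigma^n$. Both sides of $M$ have volume $\asymp\sigma^{n+1}$ in $B_\sigma(z)$. The singular set is closed and has Hausdorff dimension at most $n-7$. A point with a tangent cone contained in a halfspace is regular. Every sequence of perimeter minimizers has a subsequence which converges in $L^1_{loc}$ to a perimeter minimizer, and the boundaries then converge locally in Hausdorff distance. See [G].

\head{(F2) The Bombieri--Giusti Inequality}
There is $\beta=\beta(n)\in(0,1)$ with the following property, [BG, Theorem 6]. Let $M$ minimize area in $B_\sigma(z)$. Let $v\ge0$ be bounded, locally Lipschitz and superharmonic on $\reg M\cap B_\sigma(z)$. Then
\[ \sigma^{-n}\int_{M\cap B_{\beta\sigma}(z)}v\le C\inf_{\reg M\cap B_{\beta\sigma}(z)}v. \]
No further condition on $v$ is needed at the singular set, because this set has zero capacity; cf.\ [S].

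We use two immediate consequences. First, take for $v$ the characteristic function of a component. This shows that $\reg M\cap B_{\beta\sigma}(z)$ lies in a single component of $\reg M\cap B_\sigma(z)$. Second, let $h$ be bounded and harmonic. We apply the inequality to $\sup h-h$ and to $h-\inf h$ and iterate. This gives $\alpha=\alpha(n)\in(0,1)$ with
\begin{equation}\label{holder}
 \osc_{\reg M\cap B_s(z)}h\le C\,(s/\sigma)^\alpha\osc_{\reg M\cap B_\sigma(z)}h\qquad\text{for } 0<s\le\sigma.
\end{equation}

\head{(F3) Integrability of the Regularity Scale}
If $M$ minimizes area in $B_L\supset B_{4\sigma}(z)$, then
\[ \int_{M\cap B_\sigma(z)}r^{-2}\le C\sigma^{n-2}. \]
This is the case $p=2$ of the $L^p$ estimate for $1/r$, $p<7$, of Cheeger and Naber [CN]. The mass bound required there holds by (F1). For complete minimizers, the case $p=2$ also follows from stability and the Hardy inequality in [L].

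\head{(F4) Simon's Maximum Principle}
Two area minimizers in an open set are disjoint if their regular parts are disjoint, [S]. We use this only to include touching boundaries in Theorem \ref{T3}.

\head{(F5) Level Sets}
All superlevel sets of a function of least gradient minimize perimeter, [BDG].

\end{document}
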